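\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{remark}{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{{\rm fr}}
\newcommand{\Di}{{\rm D}}

\begin{document}

\title[Derivation of the Mott lobes]{Derivation of the Bose-Hubbard Mott lobes from the one-dimensional Bose gas}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the many-body Schr\"odinger operator of one-dimensional bosons with contact repulsion in a periodic potential, in the thermodynamic limit. We prove that its Mott lobes converge, in the semiclassical limit, to those of the quantum Bose-Hubbard chain. The error is exponentially small, and the result holds for every value of the ratio $U/J$, arbitrarily close to the critical point. In particular the continuum gas is a gapped Mott insulator wherever the Bose-Hubbard model predicts one. The proof rests on an inequality between the charge gap and the superfluid stiffness, valid for every periodic potential and every coupling. The same inequality shows that Mott phases occur only at integer filling, and that between them the gas is compressible, gapless and, for most chemical potentials, superfluid.

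\bigskip

{\it AMS classification (MSC 2020):} 81V70; 82B10; 81Q20
\end{abstract}

\maketitle

\section{Introduction}\label{Sec1}

A gas of $N$ cold bosonic atoms, confined to a narrow tube and loaded into an optical lattice, is described by the operator
\begin{equation}\label{H}
H=\sum_{i=1}^N\left(-\hbar^2\partial_{x_i}^2+V(x_i)\right)+\gamma\sum_{i<l}\delta(x_i-x_l),\qquad \gamma>0,
\end{equation}
where $V$ has period $1$. We let it act on symmetric functions on the ring $\R/L\Z$, and we define it by its quadratic form on $H^1$. For $V=0$ this is the Lieb-Liniger gas \cite{LL}, and for $\gamma=\infty$ it reduces to free fermions \cite{Gi}. No exact solution is known in general.

The best known property of such a gas is the transition from a superfluid to a Mott insulator \cite{Gr,Ha}. Let $e(\rho)$ be the ground state energy per period at density $\rho=N/L$, in the limit $L\to\infty$. If $e'$ jumps at an integer $n$, then the density equals $n$ on a whole interval of chemical potentials. This interval is the $n$-th \emph{Mott lobe}, and its length is the \emph{charge gap}. For a deep lattice the lobes are computed, following Jaksch et al.\ \cite{Ja}, from the Bose-Hubbard Hamiltonian \cite{FWGF}
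\begin{equation}\label{BH}
\widetilde H=J\sum_{j\in\Z/L\Z}(b_{j+1}-b_j)^\dagger(b_{j+1}-b_j)+\frac U2\sum_{j\in \Z/L\Z}\hat n_j(\hat n_j-1),\qquad \hat n_j=b_j^\dagger b_j .
\end{equation}
Monte Carlo computations for (\ref{H}) support this replacement \cite{As,Bo}; see also the review \cite{Ca}.

Rigorous results cover separate parts of this picture. Fukuizumi and Sacchetti \cite{FS}, and Pelinovsky and Schneider \cite{PS}, reduced the nonlinear Schr\"odinger equation with a periodic potential to its discrete version. In \cite{FS} this is done in a multiscale limit, where $\hbar\to0$ and $U/J$ stays finite, and solutions localized in one well are obtained when the nonlinearity is strong. These are statements on the mean field equation, which does not see the charge gap. A two-site Bose-Hubbard model was derived from a many-body problem with two wells in \cite{ORS}. On the lattice, Mott phases were constructed for small $J/U$ in \cite{FFU}, and both phases were found for a half-filled hard-core gas in \cite{ALSSY}. In the continuum, recent work treats condensation in the homogeneous dilute gas \cite{OA}, and the gap of a one-dimensional insulator at weak coupling \cite{Ins}. We know of no published proof that the Mott lobes of (\ref{BH}) approximate those of (\ref{H}).

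Comparing the energies is not enough for this purpose. A lobe is a corner of the convex function $e$, and an arbitrarily small perturbation can round off a corner. Stability theorems for spectral gaps do not settle the matter either. The standard ones start from a product state, a frustration-free model or free fermions, so they reach only small values of $J/U$.

The purpose of this paper is to derive the Mott lobes for all values of $U/J$. In the multiscale limit of \cite{FS} we prove that the edges of the lobes of (\ref{H}), in units of $J$, differ from those of (\ref{BH}) by an exponentially small amount (Theorem \ref{Thm3}). This yields the superfluid-Mott transition for the many-body operator (\ref{H}), at the chemical potentials predicted by the Bose-Hubbard model (Corollary \ref{Cor1}). The reason is that for (\ref{H}) a corner cannot be rounded off: $e''$ is bounded away from the integers, uniformly in $\hbar$. We obtain this from an exact inequality in finite volume (Theorem \ref{Thm1}), which also describes the two phases for a lattice of any depth (Theorem \ref{Thm2}).

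Two known ideas enter the proof of Theorem \ref{Thm1}. One is the twist of Lieb, Schultz and Mattis \cite{LSM,YOA}, which produces a low excited state with the same number of particles. The other is the theory of stable polynomials \cite{BB}, which we use to turn this excited state into a bound on the charge gap. Stability was used to obtain negative correlations for the exclusion process in \cite{BBL}. Spectral gaps of spin systems in a field were derived from the Lee-Yang property in \cite{RT}, and stability-preserving semigroups are studied in \cite{We}.

We state the limits of the result. It concerns dimension one and the contact interaction. It transfers the charge gap from (\ref{BH}) to (\ref{H}), but it does not determine where the gap of (\ref{BH}) closes, which for $n=1$ is numerically at $U/J\approx3.4$ \cite{KWM}. Our lower bound on the stiffness holds outside a small set of chemical potentials.

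Below, $C$ and $c$ denote positive constants which may change from line to line and never depend on $L$. A tilde marks the quantities which belong to (\ref{BH}). Section \ref{Sec2} contains the semiclassical estimates. In Section \ref{Sec3} we study the two phases at fixed $\hbar$. In Section \ref{Sec4} we take the multiscale limit.

\section{One-particle estimates in the semiclassical limit}\label{Sec2}

\begin{hypothesis}\label{Hyp1}
$V$ is continuous and has period $1$. Moreover $V\ge0$, and $V(x)=0$ if and only if $x\in\Z$.
\end{hypothesis}

The second sentence is used only in Lemma \ref{Lem1} and in Section \ref{Sec4}.

Let $\lambda$ be the bottom of the spectrum of $-\hbar^2\partial_x^2+V$. Let $\varphi>0$ be the corresponding periodic solution, with $\int_0^1\varphi^2dx=1$. We define
\begin{equation}\label{JU}
J=\hbar^2\left(\int_0^1\varphi^{-2}dx\right)^{-1},\qquad U=\gamma\int_0^1\varphi^4dx,\qquad u=\frac UJ .
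\end{equation}

\begin{remark}
The first band function is $\lambda+J\kappa^2+O(\kappa^4)$, which matches the band $2J(1-\cos\kappa)$ of (\ref{BH}). In a deep lattice, $\varphi$ is close on each cell to the Wannier function. Thus $J$ and $U$ play their usual roles, and $u$ corresponds to the effective nonlinearity parameter of \cite{FS}. We shall use only the definition (\ref{JU}).
\end{remark}

We introduce the cells $Q_j=[j-\frac12,j+\frac12)$, a new coordinate and two measures:
\[
y(x)=\frac{\int_0^x\varphi^{-2}}{\int_0^1\varphi^{-2}},\qquad dm=\varphi^2dx,\qquad dw=\frac{\varphi^4dx}{\int_0^1\varphi^4}.
\]
We have $y(0)=0$ and $y(x+1)=y(x)+1$, and both measures give mass $1$ to every period. Furthermore
\begin{equation}\label{kin}
\hbar^2\int|\partial_xh|^2\varphi^2dx=J\int|\partial_yh|^2dy .
\end{equation}
In the coordinate $y$ the two measures concentrate at the integers. This is measured by
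\[
\eps=\max\varphi^2\cdot\sup_{x\in Q_0}\varphi(x)^2|y(x)| .
\]

\begin{lemma}\label{Lem1}
Under Hypothesis \ref{Hyp1} there is $c>0$ such that $\eps\le e^{-c/\hbar}$ for $\hbar$ small enough.
\end{lemma}

\begin{proof}
Let $A^2=\max V$. The periodic function $v=\hbar\varphi'/\varphi$ solves $\hbar v'=V-\lambda-v^2$. At its extrema $v^2=V-\lambda\le A^2$. Hence $|\varphi'/\varphi|\le A/\hbar$, and the normalization gives $\max\varphi^2\le C/\hbar$.

A trial function supported where $V$ is small shows that $\lambda\to0$ as $\hbar\to0$. So, for $0<\delta\le\frac14$ and $\hbar$ small, $V-\lambda$ is bounded below by a positive constant on $[\delta/2,1-\delta/2]$. By the maximum principle, $\varphi^2\le e^{-c(\delta)/\hbar}$ on $[\delta,1-\delta]$. In particular $\int_0^1\varphi^{-2}\ge\frac12e^{c_0/\hbar}$, with $c_0=c(\frac14)$.

Now fix $\delta$ with $2A\delta<c_0$. For $|x|\le\delta$ the bound on $\varphi'/\varphi$ gives $\varphi(x)^2|y(x)|\le e^{(2A\delta-c_0)/\hbar}$. For $\delta\le|x|\le\frac12$ we use $|y|\le1$ and $\varphi^2\le e^{-c(\delta)/\hbar}$.
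\end{proof}

We pass from the line to the lattice by the averages $(Ph)(j)=\int_{Q_j}h\,dm$. In the other direction, for $F\in\ell^2(\Z)$, let $IF$ be its piecewise linear interpolation in the coordinate $y$. We also identify $F$ with the step function equal to $F(j)$ on $Q_j$. This embedding of $\ell^2$ in $L^2(m)$ is an isometry, and we call it $\iota$.

\begin{lemma}\label{Lem2}
Let $\Omega=Q_1\cup\dots\cup Q_R$.
\begin{itemize}
\item[i.] For $h\in H^1(\Omega)$, with $t=\int_\Omega|\partial_yh|^2dy$,
\[
\sum_{j=1}^{R-1}|Ph(j+1)-Ph(j)|^2\le t,\qquad\|h-Ph\|^2_{L^2(\Omega,m)}\le2\eps t .
\]
\item[ii.] For symmetric $h\in H^1(\Omega^2)$, with $t=\int|\partial_{y_1}h|^2dy_1\,dm(x_2)$,
\[
\Big(\sum_{j=1}^R|(P\otimes P)h(j,j)|^2\Big)^{1/2}\le\Big(\int_\Omega|h(x,x)|^2dw\Big)^{1/2}+2\sqrt{2\eps t}.
\]
\item[iii.] We have $\|I-\iota\|\le3\sqrt\eps$ and $\int|\partial_yIF|^2dy=\sum_j|F(j+1)-F(j)|^2$. For $F\in\ell^2(\Z^2)$,
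\[
\Big(\int|(I\otimes I)F(x,x)|^2dw\Big)^{1/2}\le\Big(\sum_j|F(j,j)|^2\Big)^{1/2}+C\sqrt\eps\,\|F\| .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $\int_0^1\varphi^4\ge1$, we have $dw/dm\le\varphi^2$. For $x\in Q_j$ let $a(x)=\int_{Q_j}|y(x)-y(x')|\,dm(x')$. The definition of $\eps$ gives
\begin{equation}\label{small}
\int_{Q_0}|y|\,d\nu\le\eps,\quad\int_{Q_0}a\,d\nu\le2\eps\quad(\nu=m,w),\qquad a\,\frac{dw}{dm}\le2\eps .
\end{equation}
By the Schwarz inequality,
\begin{equation}\label{point}
|h(x)-Ph(j)|^2\le a(x)\int_{Q_j}|\partial_yh|^2dy,\qquad x\in Q_j .
\end{equation}

i. The second bound follows from (\ref{small}) and (\ref{point}). For the first one write
\[
Ph(j+1)-Ph(j)=\int_{Q_j}\big(h(x+1)-h(x)\big)dm(x)=\int K_j\,\partial_yh\,dy,
\]
where $K_j(s)=m\{x\in Q_j:\ s-1<y(x)<s\}$. We have $\int K_jdy=1$ and $\sum_jK_j\le1$, so the Schwarz inequality gives the claim.

ii. For $x\in Q_j$ let $g(x)=\int_{Q_j}h(x,x')dm(x')$. Apply (\ref{point}) in the second variable and use the last bound in (\ref{small}). This gives $\int|h(x,x)-g(x)|^2dw\le2\eps t$. Next apply (\ref{point}) to $g$ on each cell and use $\int_{Q_j}a\,dw\le2\eps$. This gives
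\[
\sum_j\int_{Q_j}|g-(P\otimes P)h(j,j)|^2dw\le2\eps t .
\]
Since $w(Q_j)=1$, the triangle inequality concludes.

iii. For $x\in Q_j$ and $s=|y(x)-j|\le1$ we have $IF(x)=(1-s)F(j)+sF(j\pm1)$. Hence $|IF(x)-F(j)|\le s\sum_{|p|\le1}|F(j+p)|$, and similarly
\[
|(I\otimes I)F(x,x)-F(j,j)|\le2s\sum_{|p|,|q|\le1}|F(j+p,j+q)| .
\]
By (\ref{small}) the integral of $s^2$ over $Q_j$ is at most $\eps$, for both measures. The identity for the derivative is clear.
\end{proof}

\section{Insulating and superfluid phases at arbitrary coupling}\label{Sec3}

In this section $\hbar>0$ and $\gamma>0$ are arbitrary, and $V$ is any continuous function of period $1$. We write $\Psi=f\prod_i\varphi(x_i)$. Then $\|\Psi\|$ is the norm of $f$ in $L^2(m^{\otimes N})$, and by (\ref{kin})
\[
J^{-1}\langle\Psi,(H-N\lambda)\Psi\rangle=T(f)+uW(f),
\]
where
\begin{align*}
T(f)&=\sum_i\int|\partial_{y_i}f|^2dy_i\prod_{p\ne i}dm(x_p),\\
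W(f)&=\sum_{i<l}\int|f|^2\Big|_{x_i=x_l=x}dw(x)\prod_{p\ne i,l}dm(x_p).
\end{align*}
The form $\widetilde T+u\widetilde W$ of $\widetilde H/J$ is given by the same expressions, with differences in place of derivatives and sums in place of integrals.

Let $E_L(N)$ be the lowest eigenvalue of $(H-N\lambda)/J$, with $E_L(0)=0$. It is simple, and its normalized eigenfunction $\Psi$ is positive. We denote by $\Gamma_L(N)$ the distance to the next eigenvalue with the same $N$, and we set
\[
\Delta_L(N)=E_L(N+1)+E_L(N-1)-2E_L(N).
\]
The trial function $f={\rm const}$ gives, for both models,
\begin{equation}\label{trial}
0\le E_L(N)\le\frac{uN^2}{2L}.
\end{equation}
The \emph{superfluid stiffness} is
\begin{equation}\label{D}
D_L(N)=L\,\inf_\chi\,\frac{\hbar^2}J\int|\nabla\chi|^2\Psi^2 ,
\end{equation}
where $\chi$ runs over the real symmetric Lipschitz functions on $\R^N$ which increase by $1$ when one coordinate increases by $L$. By second order perturbation theory this is the usual response to a twist \cite{Ko}: a boundary phase $\theta$ raises the energy by $D_L(N)\theta^2/L+O(\theta^4)$.

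\begin{theorem}\label{Thm1}
Let $N\ge1$, $L\ge3$ and $\rho=N/L$. Then
\begin{equation}\label{gapineq}
0\le\Delta_L(N)\le2\Gamma_L(N).
\end{equation}
If $\rho$ is not an integer, then also
\begin{equation}\label{twist}
L\,\Gamma_L(N)\le4\pi^2D_L(N)\le4\pi^2(2\rho+u\rho^2).
\end{equation}
For the Bose-Hubbard chain (\ref{gapineq}) holds too, and $L\,\widetilde\Gamma_L(N)\le4\pi^2\rho$ if $\rho$ is not an integer.
\end{theorem}

For both models the limit $e(\rho)=\lim E_L(N)/L$, as $L\to\infty$ and $N/L\to\rho$, exists by the usual subadditivity argument for Dirichlet boxes \cite{Ru}. (Opening the ring with a partition of unity over one period costs a bounded energy.) By (\ref{gapineq}) the function $e$ is convex. We define
\[
\mu_n^\pm=e'(n\pm0),\qquad M_n=(\mu_n^-,\mu_n^+),\qquad S_n=(\mu_n^+,\mu_{n+1}^-),\qquad\Lambda_n=8\pi^2(2n+un^2).
\]
Here $M_n$, for $n\ge1$, is the Mott lobe. The interval $S_n$, for $n\ge0$, lies between two consecutive lobes, with $\mu_0^+=0$. These intervals may be empty. A ground state at chemical potential $\mu$ is a ground state of $(H-N\lambda)/J-\mu N$ on the Fock space; the physical chemical potential is $\lambda+J\mu$.

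\begin{theorem}\label{Thm2}
\mbox{}
\begin{itemize}
\item[i.] On $(n,n+1)$ the function $e$ is differentiable, and $e'$ is Lipschitz with constant $\Lambda_{n+1}$. Thus the density has no plateau at a non-integer value, and the compressibility on $S_n$ is at least $1/\Lambda_{n+1}$. Moreover, for $n\ge1$,
\[
\lim_{L\to\infty}\pm\big(E_L(nL\pm1)-E_L(nL)\big)=\mu_n^\pm .
\]
\item[ii.] {\rm (Mott insulator.)} Let $\mu\in M_n$. For large $L$ the ground state at chemical potential $\mu$ is unique and has $nL$ particles. The spectral gap above it converges to the distance from $\mu$ to $\{\mu_n^-,\mu_n^+\}$. Furthermore $D_L(nL)\le C/L$, and the one-particle density matrix $G_L$ satisfies
\[
\int_{Q_j}\int_{Q_k}G_L(x,x')\,dx'dx\le Ce^{-c\sqrt r},
\]
where $r$ is the distance between $j$ and $k$ on the ring.
\item[iii.] {\rm (Superfluid.)} Let $\mu\in S_n$. For large $L$ the particle number $N$ of any ground state satisfies $nL<N<(n+1)L$, and both $\Delta_L(N)$ and $\Gamma_L(N)$ are at most $\Lambda_{n+1}/L$. For every $\delta>0$ the inequalities
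\begin{equation}\label{SF}
\delta\le L\,\Gamma_L(N)\le4\pi^2D_L(N)
\end{equation}
hold for all $\mu\in S_n$ outside a set of Lebesgue measure at most $2\delta+o(1)$, as $L\to\infty$.
\end{itemize}
Statement i. also holds for the Bose-Hubbard chain, with $8\pi^2(n+1)$ in place of $\Lambda_{n+1}$.
\end{theorem}

\begin{remark}
Theorem \ref{Thm1} gives $L\Delta_L\le8\pi^2D_L$ at non-integer filling. In the language of Luttinger liquids this reads $K\ge\frac12$, while $K\ge1$ is expected \cite{Ca}. What matters below is that the right hand side of (\ref{twist}) depends on $\hbar$, $\gamma$ and $V$ only through $u$.
\end{remark}

\subsection{Bosons on a finite graph}

Let $X$ be a finite set with at least two points, and let $g_x\ge0$ for $x\in X$. Let $(h_{xy})$ be a real symmetric irreducible matrix with $h_{xy}\le0$ for $x\ne y$. We represent the Fock space by polynomials in $z=(z_x)_{x\in X}$, with $b_x^\dagger=z_x$ and $b_x=\partial_x$, and we consider
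\[
\mathcal H=\sum_{x,y}h_{xy}z_x\partial_y+\frac12\sum_xg_xz_x^2\partial_x^2 .
\]
On the homogeneous polynomials of degree $N$ this operator is diagonalizable. By the Perron-Frobenius theorem its lowest eigenvalue $E(N)$ is simple, and the right and left eigenvectors have positive coefficients. We define $\Gamma(N)$ and $\Delta(N)$ as before.

A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. We use two published facts.
\begin{itemize}
\item[(a)] For $0<q\le1$ the polynomial $\sum_k\binom dkq^{k(k-1)}z^k$ has only negative zeros. This is a theorem of Laguerre; see \cite{PoS,CC}.
\item[(b)] Let $\mathcal T$ be a linear operator on the polynomials of degree at most $d$ in each variable. If $\mathcal T[\prod_x(z_x+\zeta_x)^d]$ is stable in $(z,\zeta)$, then $\mathcal T$ maps stable polynomials to stable polynomials or to zero \cite[Theorem 1.1]{BB}.
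\end{itemize}

\begin{lemma}\label{Lem3}
Let $p$ be a stable polynomial in $z$ and in some further variables, on which $\mathcal H$ does not act. Then $e^{-t\mathcal H}p$ is stable for all $t\ge0$.
\end{lemma}

\begin{proof}
The first sum in $\mathcal H$ generates the substitution $z\mapsto e^{-th}z$. The matrix $e^{-th}$ has nonnegative entries and a positive diagonal, so this substitution preserves stability. The term $\frac12g_xz_x^2\partial_x^2$ generates the map $z_x^k\mapsto q^{k(k-1)}z_x^k$, with $q=e^{-tg_x/2}$. By (a), this map sends $(z_x+\zeta_x)^d$ to a constant times $\prod_i(z_x+r_i\zeta_x)$, with all $r_i>0$. So it preserves stability, by (b). The Lie product formula and Hurwitz's theorem show that $e^{-t\mathcal H}p$ is stable or zero. It is not zero, because $e^{-t\mathcal H}$ is invertible.
\end{proof}

\begin{lemma}\label{Lem4}
For every $N\ge1$ we have $0\le\Delta(N)\le2\Gamma(N)$.
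\end{lemma}

\begin{proof}
Fix $d\ge N+1$. Apply $e^{-t\mathcal H}$ to the stable polynomial $(s+\sum_xz_x)^d$ and then set all $z_x=1$. By Lemma \ref{Lem3} and Hurwitz's theorem, the resulting real polynomial $\sum_k\binom dkc_k(t)s^{d-k}$ has only real zeros. Newton's inequality gives $c_N^2\ge c_{N-1}c_{N+1}$. By the Perron-Frobenius theorem, $t^{-1}\log c_k(t)\to-E(k)$ as $t\to\infty$. Hence $\Delta(N)\ge0$ for all $N$, that is, $E$ is convex.

Write $\Delta=\Delta(N)$ and $\Gamma=\Gamma(N)$, and suppose that $\Gamma<\Delta/2$. Choose $\mu=\frac12(E(N+1)-E(N-1))$. By convexity,
\begin{equation}\label{sectors}
E(k)-\mu k\ge E(N)-\mu N+\frac\Delta2\qquad\mbox{for all }k\ne N .
\end{equation}
With a second set of variables $\zeta=(\zeta_x)$, let
\[
p_t(z,\zeta)=e^{t(E(N)-\mu N)}\,e^{-t\mathcal H}\prod_x\big(1+e^{t\mu}z_x\zeta_x\big)^d=\sum_kp_{t,k}(z,\zeta).
\]
The sum is finite. Each $p_{t,k}$ has nonnegative coefficients and is homogeneous of degree $k$ both in $z$ and in $\zeta$.

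The polynomial $1-cz_x\zeta_x$ is stable for $c>0$. So $\hat p(z,\zeta)=p_t(z,-\zeta)$ is stable, by Lemma \ref{Lem3}. As a polynomial in $z_x$ it then has its zeros in the closed lower half-plane. Therefore ${\rm Im}\,(\partial_{z_x}\hat p/\hat p)\le0$ when all variables lie in the upper half-plane. Near a real point where $\hat p\ne0$, the function $\partial_{z_x}\hat p/\hat p$ is analytic and is real for real arguments. Hence its derivative with respect to $\zeta_y$ is nonpositive there. In terms of $p_t$, this says that
\[
\partial_{z_x}\partial_{\zeta_y}\log p_t\ge0\qquad\mbox{for all }x,y,
\]
whenever all the entries of $z$ and $\zeta$ are positive. We fix such a point. By homogeneity,
\[
\sum_{x,y}z_x\zeta_y\,\partial_{z_x}\partial_{\zeta_y}\log p_t=\sum_kk^2\frac{p_{t,k}}{p_t}-\Big(\sum_kk\frac{p_{t,k}}{p_t}\Big)^2 .
\]
The right hand side is the variance of the particle number. By (\ref{sectors}), the polynomials $p_{t,k}$ with $k\ne N$ have coefficients $O(e^{-t\Delta/2})$, while $p_{t,N}$ has a positive limit. So the variance is $O(e^{-t\Delta/2})$. Since every term on the left is nonnegative, we obtain
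\begin{equation}\label{mixed}
\partial_{z_x}\partial_{\zeta_y}\log p_t=O(e^{-t\Delta/2})\qquad\mbox{for all }x,y .
\end{equation}

Now let $\psi_0,\psi_1,\dots$ be an eigenbasis of $\mathcal H$ in degree $N$, with eigenvalues $E(N)+\omega_j$ and $\omega_0=0$. Then
\[
p_{t,N}(z,\zeta)=\sum_je^{-t\omega_j}\psi_j(z)\phi_j(\zeta).
\]
The polynomial $p_{0,N}$ is a combination, with positive coefficients, of all the monomials $z^\alpha\zeta^\alpha$ with $|\alpha|=N$. Hence the $\phi_j$ are linearly independent, and $\phi_0$ has positive coefficients, as does $\psi_0$. Because $\Gamma<\Delta/2$, we have
\[
\log p_t=\log\psi_0(z)+\log\phi_0(\zeta)+e^{-t\Gamma}B(z,\zeta)+o(e^{-t\Gamma}),\qquad B=\sum_{j:\,\omega_j=\Gamma}\frac{\psi_j(z)\phi_j(\zeta)}{\psi_0(z)\phi_0(\zeta)},
\]
and this expansion can be differentiated in $z$ and $\zeta$. By (\ref{mixed}), all the derivatives $\partial_{z_x}\partial_{\zeta_y}B$ vanish on the positive orthant. So $B(z,\zeta)-B(z',\zeta)$ does not depend on $\zeta$. The linear independence of the $\phi_j$ then forces $\psi_j/\psi_0$ to be constant whenever $\omega_j=\Gamma$. This is a contradiction.
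\end{proof}

\subsection{Proof of Theorem \ref{Thm1}}

For the Bose-Hubbard chain, (\ref{gapineq}) is Lemma \ref{Lem4}. For (\ref{H}), replace the ring by the grid $X=\ell^{-1}\Z/L\Z$, the operator $\partial_x^2$ by the second difference, and $\delta$ by $\ell$ times the Kronecker symbol. Lemma \ref{Lem4} applies, with $g_x=\gamma\ell$.

For fixed $N$ and $L$, each eigenvalue of the grid problem converges as $\ell\to\infty$ to the corresponding eigenvalue of $H$. This follows from the min-max principle in the usual way. Restricting smooth symmetric functions to the grid gives the upper bound. Conversely, the multilinear interpolations of normalized grid functions of bounded energy are bounded in $H^1$. A subsequence therefore converges weakly in $H^1$, strongly in $L^2$, and strongly in $L^2$ of each hyperplane $x_i=x_l$. Along it the scalar products, the potential energy and the interaction energy converge, and the kinetic energy is lower semicontinuous. This gives the lower bound, and (\ref{gapineq}) passes to the limit.

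Next let $\rho\notin\Z$. For symmetric Lipschitz functions $F$ on $(\R/L\Z)^N$ we have the ground state identity
\begin{equation}\label{GS}
\big\langle F\Psi,\big((H-N\lambda)/J-E_L(N)\big)F\Psi\big\rangle=\frac{\hbar^2}J\int|\nabla F|^2\Psi^2 .
\end{equation}
Let $\tau$ shift all the coordinates by $1$. It leaves $\Psi$ invariant. If $\chi$ is admissible in (\ref{D}), then so is
\[
\bar\chi=\frac1L\sum_{s=0}^{L-1}(\chi\circ\tau^s-s\rho),
\]
and by convexity $\bar\chi$ does not give a larger integral. Since $\chi\circ\tau^L=\chi+N$, we have $\bar\chi\circ\tau=\bar\chi+\rho$. Hence $e^{2\pi i\bar\chi}\Psi$ is a normalized periodic function and an eigenvector of $\tau$, with eigenvalue $e^{2\pi i\rho}\ne1$. It is therefore orthogonal to $\Psi$, and (\ref{GS}) gives $\Gamma_L(N)\le4\pi^2D_L(N)/L$.

To bound the stiffness, take $\chi=L^{-1}\sum_iy(x_i)$. Write $\Psi=f\prod_i\varphi(x_i)$, and let
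\[
\sigma(x)=\Big(N\int f(x,x_2,\dots,x_N)^2\prod_{p\ge2}dm(x_p)\Big)^{1/2}.
\]
This function has period $1$, and (\ref{kin}) gives $D_L(N)\le\int_0^1\sigma^2dy\le\max\sigma^2$. Since $\int_0^1\sigma^2dm=\rho$, we have $\min\sigma\le\sqrt\rho$. By the Schwarz inequality and (\ref{trial}),
\[
\int_0^1|\partial_y\sigma|^2dy\le\frac{T(f)}L\le\frac{u\rho^2}2 .
\]
So $\max\sigma\le\sqrt\rho+\rho\sqrt{u/2}$, and (\ref{twist}) follows.

For the Bose-Hubbard chain apply $\exp(2\pi iL^{-1}\sum_jj\hat n_j)$ to the ground state. The result is orthogonal to the ground state, for the same reason as above. Its excess energy is
\[
\big(2-2\cos(2\pi/L)\big)\sum_j\langle b_j^\dagger b_{j+1}\rangle\le\frac{4\pi^2N}{L^2}.
\]
\hfill\qed

\subsection{Proof of Theorem \ref{Thm2}}

Let $\mu_L(N)=E_L(N)-E_L(N-1)$. By Theorem \ref{Thm1} this sequence is nondecreasing, and
\begin{equation}\label{spacing}
\mu_L(N+1)-\mu_L(N)=\Delta_L(N)\le\frac{\Lambda_{n+1}}L\qquad\mbox{for }nL<N<(n+1)L .
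\end{equation}

i. In the limit, (\ref{spacing}) says that $e(\rho)-\frac12\Lambda_{n+1}\rho^2$ is concave on $[n,n+1]$. Since $e$ is convex, $e'$ exists and is Lipschitz with constant $\Lambda_{n+1}$. For $1\le k\le L$, (\ref{spacing}) also gives
\[
0\le\frac{E_L(nL+k)-E_L(nL)}k-\mu_L(nL+1)\le\frac{\Lambda_{n+1}k}L .
\]
Let $L\to\infty$ with $k/L\to s$, and then let $s\to0$. We obtain $\mu_L(nL+1)\to\mu_n^+$, also for $n=0$. In the same way $\mu_L(nL)\to\mu_n^-$. The proof for the Bose-Hubbard chain is identical.

ii. Let $N=nL$. For large $L$ we have $\mu_L(N)<\mu<\mu_L(N+1)$. By convexity, the ground state has $N$ particles, and changing this number costs exactly
\[
\min\{\mu_L(N+1)-\mu,\ \mu-\mu_L(N)\}\le\tfrac12\Delta_L(N).
\]
By (\ref{gapineq}), an excitation with $N$ particles costs at least as much. This proves the statement on the gap, and it shows that $\Gamma_L(N)\ge c$.

Let $\Ex$ and $\Prob$ refer to the measure $\Psi^2dx$. In the rest of this part the constants may depend on $\hbar$. By (\ref{GS}), symmetric functions satisfy the Poincar\'e inequality
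\begin{equation}\label{Poinc}
\Ex|F-\Ex F|^2\le C\,\Ex|\nabla F|^2 .
\end{equation}
Put $\xi=L^{-1}\sum_ix_i$ and write $\Ex e^{2\pi i\xi}=a\,e^{2\pi is}$ with $a\ge0$. Since $|\nabla\xi|^2=n/L$, (\ref{Poinc}) gives $1-a^2\le C/L$. We choose $\chi=\xi-\frac1{2\pi}\sin2\pi(\xi-s)$ in (\ref{D}) and find
\[
D_L(N)\le C\,\Ex\big(1-\cos2\pi(\xi-s)\big)^2\le2C(1-a)\le C/L .
\]

For the density matrix we may assume $r\ge2$. Let $d(x)$ be the distance from $x$ to $j$ on the ring, and set
\[
Z=\sum_i(r-d(x_i))_+-Z_0,\qquad Y=r+\sum_i\min\big\{1,(2-d(x_i)/r)_+\big\}^2 ,
\]
where $Z_0$ is chosen so that $0$ is a median of $Z$. Each cell contains $n$ particles on average, so $\Ex Y\le Cr$ and $0\le Z_0\le Cr^2$. A direct computation gives
\[
|\nabla\sqrt Y|\le1/r,\qquad|\nabla Z|^2\le Y,\qquad|Z|\le CrY .
\]
Hence $\sqrt Y$ and $Z/\sqrt Y$ have gradients bounded by a constant. By \cite{GM}, inequality (\ref{Poinc}) implies that such a function differs from its median by more than $s$ with probability at most $Ce^{-cs}$. Therefore
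\[
\Ex Y^2\le Cr^2,\qquad\Prob(|Z|\ge r/4)\le Ce^{-c\sqrt r}.
\]
Now recall that
\[
G_L(x,x')=N\int\Psi(x,x_2,\dots,x_N)\Psi(x',x_2,\dots,x_N)\,dx_2\cdots dx_N .
\]
Moving a particle from $x\in Q_j$ to $x'\in Q_k$ lowers $Z$ by at least $r/2$. So $|Z|\ge r/4$ in at least one of the two configurations. Each of the two cells contains at most $4Y$ particles. By the Schwarz inequality,
\[
\int_{Q_j}\int_{Q_k}G_L\le2\sqrt n\,\Big(\Ex\big[4Y\,1_{|Z|\ge r/4}\big]\Big)^{1/2}\le Ce^{-c\sqrt r}.
\]

iii. By part i., every $\mu\in S_n$ lies in the interval $(\mu_L(nL+1),\mu_L((n+1)L))$ for large $L$, and the part of $S_n$ outside this interval has measure $o(1)$. For $\mu$ in this interval we have $nL<N<(n+1)L$, and Theorem \ref{Thm1} gives the upper bounds. The chemical potentials at which a given $N$ is a ground state particle number form an interval of length $\Delta_L(N)\le2\Gamma_L(N)$. If $L\Gamma_L(N)<\delta$, this length is less than $2\delta/L$. There are fewer than $L$ values of $N$ to consider, and (\ref{SF}) follows. \hfill\qed

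\section{Derivation of the Bose-Hubbard phase diagram}\label{Sec4}

We now compare (\ref{H}) with the chain (\ref{BH}), whose parameters are given by (\ref{JU}). The quantities $\tilde e$, $\tilde\mu_n^\pm$ and $\widetilde M_n$ of the chain depend only on $u$.

\begin{hypothesis}[Multiscale limit]\label{Hyp2}
We let $\hbar\to0$, and we choose $\gamma=\gamma(\hbar)$ so that $u$ stays in a compact subset of $(0,\infty)$.
\end{hypothesis}

Our main result is the following.

\begin{theorem}\label{Thm3}
Assume Hypotheses \ref{Hyp1} and \ref{Hyp2}. There is $\alpha>0$, depending only on $V$, such that for every $n\ge0$ and for $\hbar$ small enough
\[
\sup_{n<\rho<n+1}|e'(\rho)-\tilde e'(\rho)|\le Ce^{-\alpha/\hbar}.
\]
In particular, for every $n\ge1$, the edges of the Mott lobes satisfy
\[
|\mu_n^\pm-\tilde\mu_n^\pm|\le Ce^{-\alpha/\hbar}.
\]
The constant $C$ depends only on $n$ and on the compact set in Hypothesis \ref{Hyp2}.
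\end{theorem}

\begin{remark}
The thermodynamic limit is taken first, at fixed $\hbar$, and no assumption is made on the phase of the Bose-Hubbard chain. We have not tried to optimize $\alpha$.
\end{remark}

Together with Theorem \ref{Thm2}, this gives the phase transition for the continuum gas.

\begin{corollary}\label{Cor1}
Assume Hypothesis \ref{Hyp1}, fix $u>0$ and $n\ge1$, and let $\hbar$ be small enough.
\begin{itemize}
\item[i.] The charge gap of (\ref{H}) at filling $n$ is $J\big(|\widetilde M_n|+O(e^{-\alpha/\hbar})\big)$. If $\widetilde M_n$ is not empty, then the gas is a Mott insulator, in the sense of Theorem \ref{Thm2}-ii., on any given compact subset of $\widetilde M_n$. This applies in particular when $u>52n$.
\item[ii.] If $u$ is large enough, depending only on $n$, then $S_{n-1}$, $M_n$ and $S_n$ are all nonempty. As the chemical potential increases, the gas passes from the superfluid phase to the Mott phase and back. The two transitions occur at $\lambda+J\big(\tilde\mu_n^\pm+O(e^{-\alpha/\hbar})\big)$.
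\end{itemize}
\end{corollary}

\subsection{Proof of Theorem \ref{Thm3}}

We first compare the two models in boxes. Let $E^\fr_R(k)$ be the minimum of $T+uW$ over normalized symmetric functions on $(Q_1\cup\dots\cup Q_R)^k$, with no boundary condition. Let $E^\Di_R(k)$ be the minimum on $[0,R+1]^k$ with Dirichlet conditions. On the lattice both boxes consist of the sites $1,\dots,R$, with $R\ge2$. The free Hamiltonian contains only the internal bonds, and the Dirichlet Hamiltonian is the free one plus $\hat n_1+\hat n_R$. In this subsection the constants do not depend on $R$ or $\hbar$.

\begin{lemma}\label{Lem5}
Fix $C_0>0$. If $k\le C_0R$ and $R\sqrt\eps$ is small enough, then
\[
E^\fr_R(k)\ge\widetilde E^\fr_R(k)-CR^2\sqrt\eps,\qquad E^\Di_R(k)\le\widetilde E^\Di_R(k)+CR^2\sqrt\eps .
\]
\end{lemma}

\begin{proof}
The constant trial function shows that $E^\fr_R(k)$ and $\widetilde E^\Di_R(k)$ are at most $CR$.

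Let $f$ be the free minimizer, and let $F=P^{\otimes k}f$. We apply Lemma \ref{Lem2}-i.\ in each variable and Lemma \ref{Lem2}-ii.\ in each pair of variables. In the remaining variables we use that $P$ is a contraction. We obtain
\[
\|F\|^2\ge1-2\eps T(f),\qquad\widetilde T(F)\le T(f),\qquad\widetilde W(F)^{1/2}\le W(f)^{1/2}+2\sqrt{\eps kT(f)} .
\]
Hence $(1-C\eps R)\widetilde E^\fr_R(k)\le(1+C\sqrt{\eps R})E^\fr_R(k)$, which gives the first bound.

Now let $F$ be the Dirichlet minimizer on the lattice, extended by zero, and let $f=I^{\otimes k}F$. This function is admissible for $E^\Di_R(k)$. By Lemma \ref{Lem2}-iii.\ we have $\|I^{\otimes k'}-\iota^{\otimes k'}\|\le CR\sqrt\eps$ for all $k'\le k$. Therefore $\|f\|\ge1-CR\sqrt\eps$, and
\begin{align*}
T(f)&\le(1+CR\sqrt\eps)\,\widetilde T(F),\\
W(f)^{1/2}&\le(1+CR\sqrt\eps)\big(\widetilde W(F)^{1/2}+Ck\sqrt\eps\big).
\end{align*}
This gives the second bound.
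\end{proof}

Fix $\bar\mu>0$, and let $0\le\mu\le\bar\mu$. Define
\[
\pi(\mu)=\inf_{\rho\ge0}\big(e(\rho)-\mu\rho\big),\qquad\Pi^\#_R=\inf_{k\ge0}\big(E^\#_R(k)-\mu k\big)\quad(\#=\fr,\Di),
\]
and likewise for the lattice. Cutting a long ring into boxes gives, for both models,
\begin{equation}\label{bracket}
\frac{\Pi^\fr_R}R\le\pi(\mu)\le\frac{\Pi^\Di_R}{R+1}.
\end{equation}

Only $k\le C_0R$ matters in the two free problems. Indeed, the Schwarz inequality gives
\[
\widetilde E^\fr_R(k)\ge\frac u2\Big(\frac{k^2}R-k\Big).
\]
So we can fix an integer $C_0$ such that $\widetilde E^\fr_R(k)\ge(\bar\mu+1)k$ for $k\ge k_0=C_0R$. The same bound then holds for $\widetilde E^\Di_R(k)$. By Lemma \ref{Lem5}, $E^\fr_R(k_0)\ge\bar\mu k_0$ if $R\sqrt\eps$ is small. Moreover $E^\fr_R(k)/k$ is nondecreasing in $k$. To see this, write the energy per particle of a symmetric function as $T_1+\frac u2(k-1)W_{12}$, where $T_1$ is one term of $T$ and $W_{12}$ is one term of $W$, and freeze the last variable. Thus no $k\ge k_0$ does better than $k=0$. Lemma \ref{Lem5} now gives
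\[
\Pi^\fr_R\ge\widetilde\Pi^\fr_R-CR^2\sqrt\eps,\qquad\Pi^\Di_R\le\widetilde\Pi^\Di_R+CR^2\sqrt\eps .
\]

The minimizing state for $\widetilde\Pi^\fr_R$ satisfies $\frac u2\sum_j\langle\hat n_j(\hat n_j-1)\rangle\le\bar\mu k_0$. Hence $\sum_j\langle\hat n_j^2\rangle\le CR$, and $\langle\hat n_1+\hat n_R\rangle\le C\sqrt R$. Using it as a trial state we get $\widetilde\Pi^\Di_R\le\widetilde\Pi^\fr_R+C\sqrt R$. We also have $|\widetilde\Pi^\fr_R|\le CR$. So, by (\ref{bracket}), both $\pi(\mu)$ and $\tilde\pi(\mu)$ are within $C(R\sqrt\eps+R^{-1/2})$ of $\widetilde\Pi^\fr_R/R$. Choosing $R=\lceil\eps^{-1/3}\rceil$ we find
\[
|\pi(\mu)-\tilde\pi(\mu)|\le C\eps^{1/6},\qquad0\le\mu\le\bar\mu .
\]

By convexity $e(\rho)=\sup_\mu(\pi(\mu)+\mu\rho)$. Since $0\le e(\rho)\le u\rho^2/2$, the supremum is attained for some $\mu\in[0,2u\rho]$. The same holds for $\tilde e$. Taking $\bar\mu\ge2u(n+1)$, we conclude that
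\begin{equation}\label{EOS}
|e(\rho)-\tilde e(\rho)|\le C\eps^{1/6},\qquad0\le\rho\le n+1 .
\end{equation}

It remains to differentiate (\ref{EOS}), and this is where Section \ref{Sec3} is needed. By Theorem \ref{Thm2}-i., both $e'$ and $\tilde e'$ are Lipschitz on $(n,n+1)$ with constant $\Lambda_{n+1}$, and this constant is bounded as $\hbar\to0$. Let $\rho\in(n,n+1)$ and $0<s<\frac12$. One of the points $\rho\pm s$ lies in $(n,n+1)$. Comparing the two derivatives with the corresponding difference quotients, we get
\[
|e'(\rho)-\tilde e'(\rho)|\le\frac{2C\eps^{1/6}}s+\Lambda_{n+1}s .
\]
We choose $s=\eps^{1/12}$ and apply Lemma \ref{Lem1}. Letting $\rho$ tend to an integer from either side gives the bounds on $\mu_n^\pm$. \hfill\qed

\subsection{The lobes of the chain and proof of Corollary \ref{Cor1}}

In view of Theorems \ref{Thm2} and \ref{Thm3}, it is enough to prove the following.

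\begin{lemma}\label{Lem6}
For $n\ge1$ we have $\tilde\mu_n^+-\tilde\mu_n^-\ge u-52n$. For $n\ge0$ we have $\tilde\mu_{n+1}^->\tilde\mu_n^+$ if $u$ is large enough.
\end{lemma}

\begin{proof}
Let $e_0$ be the piecewise linear function with $e_0(n)=\frac u2n(n-1)$ at the integers. Dropping the kinetic energy gives $\tilde e\ge e_0$. The state with $n$ particles on each site gives $\tilde e(n)\le e_0(n)+2n$. So, for $0<s\le1$,
\[
\tilde e(n+s)+\tilde e(n-s)-2\tilde e(n)\ge us-4n .
\]
By Theorem \ref{Thm2}-i.\ for the chain,
\[
\tilde\mu_n^+-\tilde\mu_n^-\ge u-\frac{4n}s-8\pi^2(n+1)s .
\]
The choice $s=\frac15$ proves the first claim.

For the second, consider one bond. Let $A=b_j^\dagger b_{j+1}+b_{j+1}^\dagger b_j$ and $B=(\hat n_j-n)^2+(\hat n_{j+1}-n)^2$. The operator $A$ has zero expectation on the kernel of $B$ and is bounded there. On the orthogonal complement we have $B\ge1$ and $A\le\hat n_j+\hat n_{j+1}\le CB$. Hence $A\le\delta+C_\delta B$ for every $\delta>0$. At filling $n$,
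\[
\sum_j\hat n_j(\hat n_j-1)=Ln(n-1)+\sum_j(\hat n_j-n)^2 .
\]
It follows that $\tilde e(n)\ge e_0(n)+2n-o(1)$ as $u\to\infty$, and the same holds at $n+1$. On the other hand, use the product of the states $(|n\rangle+|n+1\rangle)/\sqrt2$ as a trial state. By convexity in the particle number, it gives
\[
\tilde e(n+\tfrac12)\le e_0(n+\tfrac12)+2n+1-\frac{n+1}2 .
\]
Thus $\tilde e$ is not affine on $[n,n+1]$ for large $u$, which is the second claim.
\end{proof}

\end{document}
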